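# Exact tensor forms and large arcs in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ball and Lavrauw attached to an arc of $\mathrm{PG}(k-1,q)$ a multihomogeneous form that gives its tangent hypersurfaces modulo the forms vanishing on the arc. They conjectured that the "modulo" can be removed. We prove this for every arc when $k\ge8$ and $q$ is an odd prime or the square of a prime $p\ge37$. We also prove it for every arc when $q$ is odd and $k\ge8q^{1/3}$, and for large arcs in every dimension. The main step is a new classification of large planar arcs. It lowers Voloch's constant $44/45$ for prime fields to $7/8$, and it proves the $\sqrt q$ conjecture for all odd squares $q\ge81$.

## 1. Introduction

Throughout, $q$ is a power of an odd prime $p$ and $k\ge3$. Let $A$ be an arc of $\mathrm{PG}(k-1,q)$ of size $q+k-1-t$, with fixed vector representatives. Since $q$ is odd, $t\ge1$. Put $\varepsilon=(-1)^{t+1}$. A function of several arguments is *$\varepsilon$-symmetric* if every transposition of arguments multiplies it by $\varepsilon$.

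Each $(k-2)$-tuple $S$ of distinct points of $A$ lies in exactly $t$ hyperplanes containing no other point of $A$. Let $f_S(X)$ be the product of their equations, and put $f_S=0$ if $S$ has a repeated entry. We scale and sign these forms as in [1]. The scaled lemma of tangents [1, Lemma 3] says that
$$(S,a)\longmapsto f_S(a)\quad\text{is $\varepsilon$-symmetric on }A^{k-1}.\tag{1}$$

### Previous results

Let $\Phi_t$ be the space of forms of degree $t$ vanishing on $A$. The main theorem of [1] gives a form $F(Y_1,\dots,Y_{k-1})$, of degree $t$ in each vector $Y_i$, which is $\varepsilon$-symmetric and satisfies $F(S,X)=f_S(X)$ for all $S$. Both properties hold only **modulo $\Phi_t$**.

Call $F$ an *exact tensor form* if both are polynomial identities. Exact forms exist when $\Phi_t=0$, and [1, §7] treats even characteristic. For odd $q$, Ball and Lavrauw conjecture that the reduction modulo $\Phi_t$ is never needed ([1, §7], [3, §14]). A partial statement in [2] is discussed in §2.

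The related planar problem is to bound the size of an arc of $\mathrm{PG}(2,q)$ that is not contained in a conic. The table compares the best bounds I know of with those proved here.

| $q$ | previous bound | this paper |
|---|---|---|
| prime | $\frac{44}{45}q+\frac89$ (Voloch [13]) and $q-\sqrt q+\frac72$ ([2]) | $\frac78(q+1)$ |
| non-square | $q-\frac14\sqrt{pq}+O(p)$ (Voloch [14]) | $q-\frac14q^{2/3}+2$ |
| square, $q\ge81$ | $q-\sqrt q+\sqrt q/p+2$ ([2]) | $q-\sqrt q+1$ |

In the second row the main terms agree for $q=p^3$, and the exponent improves for $q=p^5,p^7,\dots$. The last bound is attained by Kestenband's arcs [7], recalled in §2. That they are the largest arcs not on a conic, for odd squares $q\neq9$, is the *$\sqrt q$ conjecture* [2, §2]. The recent work on the MDS conjecture by Fan [6] and by Chen and Huang [4] concerns a different question, the maximum size of an arc.

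### New results

Call $(q,t)$ *admissible* if one of the following holds:

- **(a)** $q=p$ and $8(t-1)<q+1$;
- **(b)** $q=p^2$, $p\ge37$ and $8(t-1)<q+1$;
- **(c)** $t\le\frac14q^{2/3}$;
- **(d)** $q\ge81$ is a square and $t\le\sqrt q$.

**Theorem 1.** *An arc of size $q+k-1-t$ in $\mathrm{PG}(k-1,q)$ has an exact tensor form if $(q,t)$ is admissible or $k(t-1)\ge q-2$. Consequently, every arc of $\mathrm{PG}(k-1,q)$ has an exact tensor form in each of the following cases:*

1. *$k\ge8$ and $q=p$;*
2. *$k\ge8$ and $q=p^2$ with $p\ge37$;*
3. *$k\ge8q^{1/3}$.*

The case $k(t-1)\ge q-2$ is elementary interpolation. The rest depends on the following classification.

**Theorem 2.** *If $(q,t)$ is admissible, then every arc of size $q+2-t$ in $\mathrm{PG}(2,q)$ is contained in a conic or in a Kestenband arc. If $q$ is not a square, or if (d) holds, it is contained in a conic.*

The projection theorem in [3] says that, for $k\le q-1$, an arc whose projections from all its $(k-3)$-subsets lie on conics lies on a normal rational curve. This gives:

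**Corollary 3.** *Let $k\le q-1$. Suppose that (d) holds, or that $(q,t)$ is admissible and $q$ is not a square. Then every arc of size $q+k-1-t$ in $\mathrm{PG}(k-1,q)$ lies on a normal rational curve.*

I do not prove the tensor conjecture for all parameters. The $\sqrt q$ conjecture is known for $q=25$ by computer [5], so only $q=49$ remains open.

To prove Theorem 2 we take the double plane branched along Segre's envelope [11]. The sign in (1) produces many disjoint curves on it, and these force a rank two bundle to be unstable. This use of instability follows Reider [10] and, in characteristic $p$, Shepherd-Barron [12]. Besides standard surface theory, we use two results.

**Segre's envelope** ([11]; [1, Theorem 7]). If $k=3$ and $|A|\ge2t+2$, there is a form $G$ of degree $2t$ with $G(a\times X)=f_a(X)^2$ for all $a\in A$.

**Bogomolov's inequality in characteristic $p$** (Langer [8, Theorem 3.2]). Let $\mathcal G$ be a rank two bundle on a smooth polarised projective surface over an algebraically closed field of characteristic $p$. If $c_1(\mathcal G)^2>4c_2(\mathcal G)$, then $\mathcal G$ or one of its iterated Frobenius pull-backs is not slope semistable.

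For a vector $v$, we write $v^Q$ for its coordinatewise $Q$-th power.

## 2. Theorem 2 implies Theorem 1

Call a function on $A$ *polynomial* if it is the restriction of a form of degree $t$, possibly vector-valued.

**Lemma 4.** *Suppose that $a\mapsto f_{(T,a)}(X)$ is polynomial for every $T\in A^{k-3}$. Then $A$ has an exact tensor form.*

*Proof.* Choose points $e_i\in A$ and forms $\phi_i$ of degree $t$ such that $\phi_i(e_j)=\delta_{ij}$ and the $\phi_i$ span a complement of $\Phi_t$. Every polynomial function $\psi$ satisfies $\psi(a)=\sum_i\phi_i(a)\psi(e_i)$. Put
$$P=\sum_{i_1,\dots,i_{k-2}}\phi_{i_1}(Y_1)\cdots\phi_{i_{k-2}}(Y_{k-2})\,f_{(e_{i_1},\dots,e_{i_{k-2}})}(Y_{k-1}).$$
By hypothesis and symmetry, $S\mapsto f_S$ is polynomial in each entry. Hence $P(S,X)=f_S(X)$ for all $S$.

Obtain $P_0$ from $P$ by replacing each $f(Y_{k-1})$ by $\sum_jf(e_j)\phi_j(Y_{k-1})$. By (1), $P_0$ is $\varepsilon$-symmetric. The difference $P_1=P-P_0$ is $\varepsilon$-symmetric in its first $k-2$ arguments and vanishes when its last argument lies in $A$. Let $P_1^{(i)}$ be $P_1$ with arguments $i$ and $k-1$ exchanged. Then
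$$F=P_0+P_1+\varepsilon\sum_{i=1}^{k-2}P_1^{(i)}$$
is $\varepsilon$-symmetric. Since $P_1^{(i)}(S,X)=0$, we have $F(S,X)=f_S(X)$. ∎

**Kestenband arcs.** Let $q=r^2$. Let $B_i(X,Y)=X^{\mathsf T}N_iY^r$, for $i=1,2$, be Hermitian forms on $\mathbb F_q^3$ all of whose nontrivial $\mathbb F_r$-combinations are nondegenerate. A *Kestenband arc* $\mathcal K$ is the (nonempty) set of points with $B_1(X,X)=B_2(X,X)=0$. We recall its tangents.

Fix $a\in\mathcal K$ and put $l_i(X)=B_i(X,a)$. The cubic $\det(\lambda N_1+\mu N_2)$ has no root over $\mathbb F_r$, hence none over $\mathbb F_q$. So $l_1,l_2$ are independent over $\mathbb F_q$. We have
$$B_i(X+\lambda a,X+\lambda a)=B_i(X,X)+\mathrm{Tr}_{\mathbb F_q/\mathbb F_r}(\lambda^rl_i(X)).$$
If $l_1(X),l_2(X)$ are independent over $\mathbb F_r$, the line $aX$ therefore contains exactly one further point of $\mathcal K$. Otherwise it is the tangent at $a$ to a nondegenerate Hermitian curve containing $\mathcal K$, so it contains no further point. Thus $\mathcal K$ is an arc of size $q-r+1$, and its $r+1$ tangents at $a$ are the factors of $l_1l_2^r-l_2l_1^r=F^+(a,X)$, where
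$$F^+(Y,X)=B_1(X,Y)B_2(Y,X)-B_2(X,Y)B_1(Y,X).$$

*Proof of Theorem 1.* Suppose first that $k(t-1)\ge q-2$, that is, $|A|\le(k-1)t+1$. For each $a\in A$, the other points can be covered by $t$ hyperplanes avoiding $a$. So every function on $A$ is polynomial, and Lemma 4 applies.

Now let $(q,t)$ be admissible, and let $T$ consist of $k-3$ distinct points of $A$. Projection from $T$ gives a planar arc $\bar A$ of size $q+2-t$, with tangent forms $f_a=f_{(T,a)}$. By Theorem 2, $\bar A$ lies in a conic or Kestenband arc $A^+$. Let $F^+$ be the polar form of the conic, or the form above. Then
$$F_T(Y,X)=F^+(Y,X)\prod_{e\in A^+\setminus\bar A}\det(Y,X,e)$$
is $\varepsilon$-symmetric of bidegree $(t,t)$, and $F_T(a,X)=c_af_a(X)$ with $c_a\ne0$. For $a\neq b$ we have $f_a(b)=\varepsilon f_b(a)\ne0$, so all the $c_a$ are equal. The pull-back of $F_T$ to $\mathbb F_q^k$ vanishes when $Y$ is an entry of $T$. Hence Lemma 4 applies. The same argument works for $t=1$ and any odd $q$, by Segre's theorem that every oval is a conic.

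In cases 1–3 we may therefore assume that $t\ge2$ and $k(t-1)\le q-3$. If $k\ge8$, then $8(t-1)<q+1$. If $k\ge8q^{1/3}$, then $t\le2(t-1)\le\frac14q^{2/3}$. In each case $(q,t)$ is admissible. ∎

**Remark.** For $k=3$, [2, Theorem 14] (arXiv numbering) asserts that $F(a,X)=f_a(X)$ can be arranged at all the $e_i$ and at up to $\binom{t+2}2$ further prescribed points. Applied one point at a time, this would give $f_a=\sum\phi_i(a)f_{e_i}$, and Lemma 4 would then give the whole conjecture. I do not use that statement. Its proof takes a nonzero solution of a homogeneous linear system and rescales it so that one specialisation equals $f_e$. But for $0\ne\phi\in\Phi_t$, the form $\phi(X)\phi(Y)$ solves the system and specialises to zero, and I do not see how to exclude such solutions.

## 3. The double plane

From now on $A$ is a planar arc of size $n=q+2-t$, and we assume that
$$n>7(t-1)\qquad\text{and}\qquad A\text{ is not contained in a conic.}$$
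The inequality is equivalent to $8(t-1)<q+1$. It holds for every admissible pair, and it implies $n\ge2t+2$. Also $n\ge6$, since smaller arcs lie on conics.

We work over $K=\overline{\mathbb F}_q$. Let $\Pi$ be the dual plane, with coordinates $Z$, and let $\ell_a$ be the line $a\cdot Z=0$. No three of these lines are concurrent.

Write Segre's form as $G=\Gamma^2G_0$, with $G_0$ squarefree of degree $2\tau\le2t$. Define a form $g_a$ of degree $\tau$ on $\ell_a$ by $f_a(X)=(\Gamma g_a)(a\times X)$. Then $g_a^2=G_0|_{\ell_a}$, and $g_a$ has $\tau$ distinct zeros, all rational over $\mathbb F_q$. From (1) and $b\times a=-a\times b$ we get
$$g_a=-g_b\ne0\quad\text{at }\ell_a\cap\ell_b.\tag{2}$$

Applying (2) to three lines shows that $\tau\neq0$. Suppose $\tau=1$. The conic $G_0=0$ is not a line pair, since otherwise every $\ell_a$ would pass through its vertex. So it is smooth, and $A$ lies on the dual conic, contrary to assumption. Hence $\tau\ge2$. Put
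$$u=\tau-1\ge1,\qquad \nu=n/u>7.$$

Let $\mathcal X_0$ be the normal double plane $w^2=G_0(Z)$ and let $\mathcal X$ be its minimal resolution. Let $\pi:\mathcal X\to\Pi$ be the projection and $H$ the pull-back of a line, so that $H^2=2$. Above $\ell_a$ lie the two curves $w=g_a$ and $w=-g_a$ of $\mathcal X_0$. Let $C_a,C_a'$ be their strict transforms on $\mathcal X$.

Let $D_a,D_a'$ be their Mumford pull-backs [9]. Thus $D_a$ is $C_a$ plus an effective rational combination of exceptional curves lying over the curve $w=g_a$, and $D_a$ is orthogonal to every exceptional curve.

By (2), **the divisors $D_a$ are pairwise disjoint**. Moreover,
$$H\cdot D_a=1,\qquad C_a\cdot D_a=D_a^2\ge-u.\tag{3}$$
To see the inequality, extend $g_a$ to a form on $\Pi$. The section $w-g_a$ of $\tau H$ vanishes on $C_a$ but not on $C'_a$, so $D_a\cdot D'_a\le\tau$. Since $D_a+D_a'=\pi^*\ell_a$, we get $D_a^2\ge1-\tau$.

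## 4. An unstable bundle

Let $Q\ge1$ be a power of $p$, and let $y\in\mathbb P^2(K(\mathcal X))$ satisfy
$$y\cdot Z^Q=0.\tag{4}$$
Represent $y$ by three sections of a line bundle $L$ with no common divisorial zero. Then $L$ is nef. Define
$$m=L\cdot H-2Q,\qquad \beta=\frac1u\sum_{a\in A}L\cdot D_a\ge0,\qquad j_a=\operatorname{ord}_{C_a}(y\times a^Q).$$
Call $a$ *good* if $j_a\ge1$, that is, if $y$ contracts $C_a$ to the point $a^Q$. Let $\bar y$ be the conjugate of $y$ over $K(\Pi)$.

**Lemma 5.**

1. *We have $m\ge0$. There is a form $\Psi(Y,Z)$ of bidegree $(2,m)$, with no nonconstant factor depending only on $Z$, whose two zeros on the line $Y\cdot Z^Q=0$ are $y$ and $\bar y$.*
2. *For every $a\in A$, we have $Q\le L\cdot D_a+j_au$.*
3. *If $Q>1$ and $y$ is not a $p$-th power, then $\sum_a\max(j_a-1,0)\le2Q+2m+2u$.*

*Proof.* 1. The norm $(y\cdot U)(\bar y\cdot U)$ is a quadratic form in $U$. Its coefficients are forms in $Z$ of degree $L\cdot H$ with no common factor.

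Let $\mathcal V$ be the cokernel of $Z^Q:\mathcal O_\Pi(-Q)\to\mathcal O_\Pi^3$. The cross product with $Z^Q$ identifies $\mathcal V(-Q)$ with the bundle of vectors orthogonal to $Z^Q$. So the norm is a nonzero section of $(\mathrm{Sym}^2\mathcal V)(m)$. There is an exact sequence
$$0\to\mathcal O(m-Q)^3\to\mathcal O(m)^6\to(\mathrm{Sym}^2\mathcal V)(m)\to0.$$
Line bundles on $\Pi$ have no $H^1$, so the section lifts. Hence $m\ge0$ and $(y\cdot U)(\bar y\cdot U)=\Psi(U\times Z^Q,Z)$ for a form $\Psi$ as claimed.

2. We may assume $j_a<Q$. Let $J$ be the divisor of common zeros of the nonzero triple $y\times a^Q$. Removing $J$ leaves a triple of sections of the nef bundle $L-J$. By (4),
$$Z^Q\times(y\times a^Q)=(a\cdot Z)^Qy.$$
So on $C_a$ the remaining triple is nonzero and parallel to $Z^Q$. Therefore $(L-J)\cdot D_a\ge(L-J)\cdot C_a\ge Q$. Also $J\cdot D_a\ge j_aC_a\cdot D_a\ge-j_au$ by (3). Add these two inequalities.

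3. Differentiating (4) gives $dy\cdot Z^Q=0$. Hence $y\times dy=Z^Q\omega$ for a section $\omega$ of $\Omega^1_{\mathcal X}(2L-QH)$. This section is nonzero because $y$ is not a $p$-th power. It vanishes along $C_a$ to order at least $j_a-1$.

Since $w\,\partial_iw=\frac12\partial_iG_0$, the fields $w\,\partial/\partial Z_i$ are sections of $T_{\mathcal X}(uH)$ that are regular away from the exceptional curves. They span the tangent space generically. Contracting $\omega$ with a suitable one gives a nonzero section of $2L-QH+uH$, regular away from the exceptional curves. Intersecting its divisor with $H$ gives
$$\sum_a\max(j_a-1,0)\le2(2Q+m)-2Q+2u.\qquad∎$$

Fix a real number $\xi$ with
$$0<\xi\le\frac4{\nu-3},\qquad \xi+\frac4\xi<\nu-2.\tag{5}$$
Then $\xi<1$. The value $\xi=4/(\nu-3)$ satisfies (5).

**Proposition 6.** *There is a solution $(Q,y)$ of (4) such that either $Q=1$ or $y$ is not a $p$-th power, and*
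$$m+\beta<\xi Q.\tag{6}$$

*Proof.* Choose $0<\xi'<\xi$ with $\xi'+4/\xi'<\nu-2$. Put $D=\sum D_a$. For $0<s\le1/u$, the class $\bar H=H+sD$ is nef by (3), and
$$h:=\bar H^2\ge2+2sn-s^2nu.$$
The right side tends to $\nu+2$ as $s\to1/u$. So we can choose such an $s$, and a power $Q$ of $p$, for which $E=QsD$ is an integral divisor and
$$su\xi\ge\xi',\qquad h>\xi'+4+4/\xi'>8.$$

We have $QsD_a\le Q\pi^*\ell_a$, so $a^Q\cdot Z^Q$ vanishes on the scheme $QsD_a$. Thus $v\mapsto a^Q\cdot v$ defines a surjection $\pi^*\mathcal V\to\mathcal O_{QsD_a}$. Since the $D_a$ are disjoint, these combine to a surjection $\pi^*\mathcal V\to\mathcal O_E$. Its kernel $\mathcal G$ is a rank two bundle. From $c_1(\pi^*\mathcal V)=QH$ and $c_2(\pi^*\mathcal V)=2Q^2$ we get
$$c_1(\mathcal G)=QH-E,\qquad c_2(\mathcal G)=2Q^2-QH\cdot E,\qquad c_1^2-4c_2=Q^2(h-8)>0.$$

Frobenius pull-back replaces $(Q,E)$ by $(pQ,pE)$ in this construction. By Bogomolov's inequality we may therefore assume that $\mathcal G$ has a saturated invertible subsheaf $N$ such that $\delta=2N-c_1(\mathcal G)$ is positive on an ample class. Since $c_2\ge N\cdot(c_1-N)$, we have $\delta^2\ge Q^2(h-8)>0$. The Hodge index theorem gives
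$$\delta\cdot\bar H\ge Q\sqrt{h(h-8)}.$$

Let $N+E'$, with $E'\ge0$, be the saturation of $N$ in $\pi^*\mathcal V$, and put $L=QH-N-E'$. The composite $\mathcal O^3\to\pi^*\mathcal V\to L$ is a solution $y$ of (4) with no divisorial zero. Since $\delta=Q\bar H-2L-2E'$ and $\bar H$ is nef,
$$\frac{L\cdot\bar H}{Q}\le\frac{h-\sqrt{h(h-8)}}2<2+\xi'.$$
For the last inequality, the middle term is the smaller root of $x^2-hx+2h$, and this polynomial is negative at $x=2+\xi'$.

Now $L\cdot\bar H=2Q+m+su\beta$. Hence $su(m+\beta)\le m+su\beta<\xi'Q$, which gives (6).

Finally, if $Q>1$ and $y$ is a $p$-th power, replace $y$ by its $p$-th root and $Q$ by $Q/p$. This divides $L$, $m$ and $\beta$ by $p$, so it preserves (4) and (6). Repeat as long as possible. ∎

Fix such a solution. Write $\Psi=Y^{\mathsf T}M(Z)Y$ with $M$ symmetric, and put
$$G_1(Z)=-(Z^Q)^{\mathsf T}\operatorname{adj}M(Z)\,Z^Q.$$
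This form has degree $2Q+2m$. It is the discriminant of $\Psi$ on the line $Y\cdot Z^Q=0$, by the identity
$$-(v\times v')^{\mathsf T}\operatorname{adj}M\,(v\times v')=(v^{\mathsf T}Mv')^2-(v^{\mathsf T}Mv)(v'^{\mathsf T}Mv').\tag{7}$$
Restricting $\Psi(y,Z)=0$ to $C_a$ shows that
$$a\cdot Z\ \text{ divides }\ \Psi(a^Q,Z)\quad\text{for every good }a.\tag{8}$$

**Proposition 7.**

1. *Fewer than $u$ points of $A$ fail to be good, and $Q<\dfrac{\nu+2}{\nu-4}\,u<3u$.*
2. *The form $\Psi$ is irreducible, and $G_1$ is a nonzero multiple of $G_0$. Moreover $\tau\le Q+m$ and $1\le m<Q$. In particular, $Q\ge p$.*
3. *We have $n<\Theta(m):=4Q(Q-1)/m+7Q+3m-3$. The function $\Theta$ decreases on $[1,Q-1]$, so $n<4Q^2+3Q$.*

*Proof.* 1. If $a$ is not good, then $L\cdot D_a\ge Q$ by Lemma 5(2). Since $\sum L\cdot D_a=u\beta<uQ$, there are fewer than $u$ such points.

The bound on $Q$ is clear if $Q=1$. Otherwise sum Lemma 5(2) over $A$, divide by $u$, and use Lemma 5(3) and (6):
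$$\nu Q\le\beta+n+2Q+2m+2u<4Q+(\nu+2)u.$$

2. Suppose $y=\bar y$. Then $y$ is given by three coprime forms on $\Pi$ of degree $(2Q+m)/2<9u/2$. If $a,b$ are distinct good points, the value of this triple at $\ell_a\cap\ell_b$ is parallel to both $a^Q$ and $b^Q$, hence zero. So the three forms have at least $n-u>6u$ common zeros on $\ell_a$. They then vanish on $\ell_a$, contradicting coprimality.

Thus $y$ generates $K(\mathcal X)$ over $K(\Pi)$. So $\Psi$ has no factor linear in $Y$, and it is irreducible. Also $G_1$ is $G_0$ times a nonzero square in $K(Z_1,Z_2,Z_3)$. As $G_0$ is squarefree, it divides $G_1$, and hence $\tau\le Q+m$.

If $m=0$, then $G_1$ is the $Q$-th power of a quadratic form, which forces $\tau\le1$. So $m\ge1$. Finally $m<Q$ by (6).

3. By (5) and (6), $\nu<4Q/m+3$. Hence $n=\nu u<(4Q/m+3)(Q+m-1)=\Theta(m)$. The derivative $3-4Q(Q-1)/m^2$ is negative on $[1,Q-1]$. ∎

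## 5. Cases (a) and (d) of Theorem 2

By Proposition 7,
$$p\le Q<3(t-1)<q.\tag{9}$$
This is impossible when $q=p$, which proves case (a).

In case (d), write $q=r^2$ with $r\ge9$. Then $u\le r-1$, $n\ge r^2-r+2$ and $\nu\ge r+2/(r-1)$. The number $45/(8r)$ satisfies the second inequality of (5). Indeed, it suffices that
$$2+\frac{45}{8r}<\frac{13r}{45}+\frac2{r-1},$$
which holds for $r=9$ and for $r\ge11$. So we may take $\xi=\min\{4/(\nu-3),\,45/(8r)\}$.

Since $Q<3r$ and both are powers of $p$, we have $Q\le r$. If $Q\le r/3$, Proposition 7(3) gives $n<4r^2/9+r$, which is false. Hence $Q=r>u$ and $m+\beta<45/8$.

By Lemma 5(2), every $a\in A$ has $j_a\ge2$ or $L\cdot D_a\ge1$. Using Lemma 5(3) and $m\ge1$, we obtain
$$n\le u\beta+2r+2m+2u<\tfrac{37}8(r-1)+4r<r^2-r+2.$$
This contradiction shows that in case (d) every arc lies on a conic. ∎

## 6. Recognising Kestenband arcs

**Proposition 8.** *If $q=Q^2$ and $Q\ge37$, then $A$ is contained in a Kestenband arc.*

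In case (b), inequality (9) forces $Q=p$. So this proposition proves case (b).

*Proof.* Write $r=Q$. Since $n>7r^2/8>\Theta(6)$, we have $m\le5$ and hence $u\le r+4$. Thus more than $7r^2/8-r-4>24r+100$ points are good.

**Step 1: $\Psi(y,\cdot)$ has a linear factor.** Put $x=(\nabla_Z\Psi)(y,Z)$, a triple of sections of $2L+(m-1)H$.

Suppose $x=0$. Differentiating $\Psi(y,Z)=0$ and (4) shows that $dy$, like $y$, is orthogonal to $M(Z)y$ and to $Z^Q$. These two vectors are independent because $G_1\neq0$. Hence $y\times dy=0$, which is false. So $x\ne0$.

For a constant vector $v$, the expression $\Psi(y,v\times x)$ is a section of $2(m+1)L+m(m-1)H$. The intersection of this class with $H$ is
$$4(m+1)r+4m^2\le24r+100.$$
If $a$ is good, (8) shows that $x$ is parallel to $a$ on $C_a$, and then that the section vanishes on $C_a$. There are more than $24r+100$ such curves, so the section is zero for every $v$. Thus $x\cdot U$ divides $\Psi(y,U)$.

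**Step 2: a correspondence between two planes.** The map $y$ is dominant. Otherwise its image would be a curve with tangent line $Z^Q$ at $y$, because $y\times dy=Z^Q\omega$. Then $Z$ would depend on only one parameter, which is absurd.

So $\Psi(y,U)$ is irreducible over $K(y)$. It is not a polynomial in $U^p$, since $x\ne0$. It is therefore a product of $m$ distinct conjugate linear forms, and it is the norm of $x\cdot U$ up to a factor in $K(y)$.

Let $W\subset\mathbb P^2\times\mathbb P^2$ be the closure of the image of $(y,x)$. Let $\eta,\chi$ be the two hyperplane classes on a resolution of $W$. The first projection has degree $m$. For general $U$ it pushes the divisor $x\cdot U=0$ forward to the conic $\Psi(\cdot,U)=0$. Together with the Hodge index theorem, this gives
$$\eta^2=m,\qquad\eta\cdot\chi=2,\qquad m\chi^2\le4.$$

The conics $\Psi(\cdot,U)$ have no common component, so they have at most four common points. Let $A'$ be the set of good $a$ for which $a^r$ is not one of these points. By specialisation, every linear factor of a nonzero form $\Psi(Y_0,\cdot)$ comes from a point of $W$ above $Y_0$. Hence (8) gives
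$$(a^r,a)\in W\quad\text{for all }a\in A',\qquad |A'|>\tfrac34q+3.$$

If $\chi^2=0$, the second projection of $W$ is a curve of degree at most $\eta\cdot\chi=2$. Then $A'$ lies on a nondegenerate conic. Some point of $A$ is off this conic, and it lies on at most two of its tangents. Each secant through that point contains at most one point of $A'$, so $|A'|\le(q+3)/2$, a contradiction.

Therefore $m=1$, or $\chi^2=1$, or $m=\chi^2=2$.

**Step 3: sesquilinear equations.** We find a set $A''\subset A'$, omitting at most three points, such that
$$\Lambda=\{N\in K^{3\times3}:a^{\mathsf T}Na^r=0\text{ for all }a\in A''\}$$
has dimension at least two or contains a nonzero singular matrix.

*Suppose $m=1$ or $\chi^2=1$.* Then $W$ is the graph of a quadratic map in one direction or the other. Since $a^{r^2}=a$, in both cases there is a triple $\kappa$ of coprime quadratic forms with
$$a^r\times\kappa(a)=0\qquad(a\in A').$$
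Let $\kappa'$ be obtained by raising the coefficients of $\kappa$ to the $r$-th power. Then the quintics $X\times\kappa'(\kappa(X))$ vanish on $A'$.

The forms $X^r\times\kappa(X)$ have finitely many common zeros. Indeed, on a common curve $\kappa$ would be $X^r$ times a section of $\mathcal O(2-r)$, hence zero. If one of the quintics were nonzero, Bézout's theorem would give $|A'|\le5(r+2)$, which is false. So the quintics vanish identically. Also $\kappa'\circ\kappa\neq0$, since $\kappa$ is nonconstant and $\kappa'$ has finitely many zeros. Hence $\kappa$ is birational.

Up to linear changes in source and target, a birational quadratic map is one of
$$(X_2X_3,X_1X_3,X_1X_2),\quad(X_1^2,X_1X_2,X_2X_3),\quad(X_1^2,X_1X_2,X_2^2-X_1X_3).$$
Each has at most three base points and satisfies two independent identities $X^{\mathsf T}N\kappa(X)=0$. Removing the base points from $A'$ gives $\dim\Lambda\ge2$.

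*Suppose $m=\chi^2=2$.* As a quadratic form in $U$, $\Psi(Y,U)$ has generic rank two. Its adjugate is $\Delta(Y)v(Y)v(Y)^{\mathsf T}$, where $v$ is a triple of coprime forms and $\deg\Delta+2\deg v=4$. If $\Delta$ were constant, $\Psi$ would split over $K(Y)$. So $\deg v\le1$.

On $W$ we have $x\cdot v(y)=0$. Since $A'$ is not collinear, $v$ is a nonzero linear map. If $v$ were invertible, $W$ would lie in the flag variety $x\cdot v(y)=0$, where the relation $\eta^2-\eta\chi+\chi^2=0$ holds. On $W$ the left side equals $2$. So $v$ is singular, and its matrix lies in $\Lambda$ with $A''=A'$.

**Step 4: conclusion.** The space $\Lambda$ is defined over $\mathbb F_q$, and its $\mathbb F_q$-points are stable under conjugate transposition. So it is spanned by Hermitian matrices. A degenerate Hermitian curve is covered by $r+1$ lines, so it cannot contain $A''$. Hence every nonzero Hermitian matrix in $\Lambda$ is nonsingular. Step 3 then forces $\dim\Lambda\ge2$. Thus $A''$ lies in a Kestenband arc $\mathcal K$.

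The arc $\mathcal K$ is complete. Indeed, a larger arc would lie on a conic by case (d), whereas a conic meets a nondegenerate Hermitian curve in at most $2r+2$ points.

Suppose $e\in A\setminus\mathcal K$. Then $e$ lies on a secant of $\mathcal K$. Segre's form for $\mathcal K$ has degree $2r+2$, and it vanishes at tangents but not at secants. So $e$ lies on at most $2r+2$ tangents. Each secant through $e$ contains at most one point of $A\cap\mathcal K$. Therefore
$$|A''|\le\tfrac12(|\mathcal K|+2r+2)=\tfrac12(q+r+3)<\tfrac34q,$$
a contradiction. Hence $A\subset\mathcal K$. ∎

## 7. Case (c) of Theorem 2

Assume $q\ge8t^{3/2}$. We show that $q=Q^2$ and $Q\ge37$.

**Estimates.** Put $z=\sqrt\tau$. Then $n\ge8t^{3/2}-t+2\ge8z^3-z^2+2$. In particular $\nu>10$, so $Q<2u$ by Proposition 7(1). By (5), (6) and Proposition 7(1),
$$m<\frac{4u(\nu+2)}{(\nu-3)(\nu-4)}<\frac{4u}{\nu-9}\le\frac{4(z^2-1)^2}{8z^3-10z^2+11}<\frac{2z}3.\tag{10}$$
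The last inequality is equivalent to $4z^2(z-2)(z-3)+22z-12>0$, which holds for $z\ge1$. Since $m\geq1$, it follows that $\tau\ge3$, that $q>27$, and that $m+1\le2m^2<\tau$.

**A polynomial with many rational roots.** There are more than $9u$ good points, and $\deg G_1<8u$. Choose a good $a$ such that $G_1$ does not vanish identically on $\ell_a$. By (7) and (8),
$$G_1(a\times X)=\big((a^Q)^{\mathsf T}M(a\times X)X^Q\big)^2.$$
Take a basis $a,e_1,e_2$ of $\mathbb F_q^3$ with $e_1\in A$, and set $X=\zeta e_1+e_2$. The expression being squared becomes a nonzero polynomial
$$\zeta^Q\alpha_1(\zeta)+\alpha_0(\zeta),\qquad\deg\alpha_i\le m.$$
It has at least $\tau$ distinct roots in $\mathbb F_q$, because $G_0$ divides $G_1$. Hence $\alpha_1\ne0$.

Let $\rho=-\alpha_0/\alpha_1$, and let $\mu\le m$ be its degree in lowest terms. At least $\tau-m+\mu$ elements of $\mathbb F_q$ satisfy $\zeta^Q=\rho(\zeta)$. Since $\tau>m+1$, we have $\mu\ge1$. Let $\tilde\rho$ be obtained by raising the coefficients of $\rho$ to the $Q$-th power. The same elements satisfy
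$$\zeta^{Q^2}=\tilde\rho(\rho(\zeta)),\tag{11}$$
and the right side has degree $\mu^2$. Note that $\mu^2+m-\mu\le m^2$.

**The case $Q^2>q$ is impossible.** Put $e=Q^2/q$. Then $e<4z^4/(8z^3)=z/2$. On $\mathbb F_q$, equation (11) reads $\tilde\rho(\rho(\zeta))=\zeta^e$. Unless this is an identity of rational functions, it has at most $\mu^2+e$ solutions. That would give
$$\tau\le m^2+e<\tfrac49z^2+\tfrac12z<\tau.$$
So it is an identity. Since $p\mid e$, the chain rule gives $\rho'=0$. Then $\zeta^Q-\rho(\zeta)$ is a $p$-th power, and it has at most $(Q+\mu)/3$ distinct zeros. Therefore
$$\tau\le Q/3+m<\tfrac23(u+z)<\tau,$$
a contradiction.

**The case $Q^2<q$ is impossible.** Put $e=q/Q^2$. Raising (11) to the power $e$ gives $\tilde\rho(\rho(\zeta))^e=\zeta$. This is not an identity, so
$$\tau\le em^2+1.$$
From $7q/8<n<4Q^2+3Q\le5Q^2$ we get $e\in\{3,5\}$.

If $e=5$, then $Q\ge5$ and $q\ge125$, so $t\le q/20$. This gives $n>4.75\,Q^2>4Q^2+3Q$, a contradiction.

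If $e=3$, then $Q\ge9$ because $q>27$. Hence
$$\Theta(2)=2Q^2+5Q+3<\tfrac{21}8Q^2<n,$$
so $m=1$. Then $\tau\le4$ and $Q<2u\le6$, a contradiction.

**Conclusion.** We have shown that $q=Q^2$. From $Q<2u<\frac12Q^{4/3}$ we get $Q\ge9$. Since $A$ is not contained in a conic, case (d) gives $t>Q$. So $Q<\frac14Q^{4/3}$, that is, $Q>64$. By Proposition 8, $A$ lies in a Kestenband arc.

This completes the proof of Theorem 2, and hence of Theorem 1. ∎
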